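\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qlbar}{\overline{\Q}_l}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\mubar}{\overline{\mu}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Vbar}{\overline{\mathcal{V}}}
\newcommand{\Fl}{\overline{\mathcal{F}}}
\newcommand{\Xtri}{X_{\mathrm{tri}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
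\numberwithin{equation}{subsection}

\begin{document}
\title{Companion forms for $\GL_n$ without self-duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the companion forms theorem of Gee and Geraghty to $n$-dimensional Galois representations of CM fields which need not be conjugate self-dual. Under global hypotheses, an ordinarily automorphic mod $l$ representation occurs in cohomology in every weight in which it locally has ordinary crystalline lifts. The prime $l$ may ramify arbitrarily, and no genericity is required above $l$. We deduce the modularity of the corresponding Serre weights.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction.}
\subsection{}
Serre predicted that an ordinary eigenform of weight $k<l$ whose mod $l$ Galois representation splits at $l$ is congruent, up to twist, to an ordinary eigenform of weight $l+1-k$. This was confirmed by Gross and by Coleman and Voloch (\cite{Gro}, \cite{CV}). The two forms correspond to two stable lines in the local representation. In dimension $n$ one expects a companion for each stable full flag.

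Gee and Geraghty \cite{GG} proved a theorem of this kind for conjugate self-dual representations $\rhobar$ of the Galois group of a CM field. If $\rhobar$ is ordinarily automorphic and has big image, they show that it is automorphic in every weight in which it locally has ordinary crystalline lifts. Bigness has since been weakened to adequacy \cite{Tho}, ordinary lifts have been replaced by potentially diagonalisable ones (\cite{BLGGT}, \cite{BLGG}), and the splitting hypotheses have been removed \cite{BG}. In each case one constructs a global lift by the method of Khare and Wintenberger, and proves its automorphy using soluble base change. This strategy depends on self-duality. Without it, global lifts of a given weight are not expected to exist, and by Clozel's purity lemma most weights carry no cuspidal representation at all. The companions must be sought among torsion cohomology classes, to which Arthur--Clozel base change does not apply.

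In this paper we remove the hypothesis of self-duality. Let $\pi$ be an ordinary regular algebraic cuspidal representation of $\GL_n$ over a CM field $F$, let $l>n$, and let $\rhobar$ be the associated mod $l$ representation. Theorem \ref{main} states, under global hypotheses on $F$ and $\rhobar$, that \emph{$\rhobar$ occurs in the ordinary cohomology of weight $\lambda$, at the tame level of $\pi$ and with no level at $l$, whenever it has ordinary crystalline lifts of weight $\lambda$ at the places above $l$}. At Iwahori level, every stable flag gives a companion in every compatible weight. One may also start from a form of Fontaine--Laffaille weight, or from a torsion class if the relevant cohomology lies in the expected range of degrees.

The closest earlier result that we know is that of Le and Le Hung \cite{LLH}. Starting, as we do, from a form in characteristic zero, they determine all the Serre weights of $\rhobar$ when $l$ is unramified in $F$ and $\rhobar$ is tame and sufficiently generic above $l$. Their genericity condition is inexplicit and forces $l$ to be large. We treat mainly the ordinary weights, but we allow arbitrary completions $F_v$, wild ramification, and any coincidences among the diagonal characters; for example $\rhobar|_{G_{F_v}}$ may be trivial.

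Our theorem does not formally contain that of \cite{GG}. Like \cite{LLH}, we use Hevesi's local-global compatibility theorem \cite{Hev}, which requires $\rhobar$ to be decomposed generic and $F$ to have enough places above $l$. The classes that we produce may be torsion, and we do not change inertial types away from $l$.

The paper is arranged as follows. Section \ref{sec:galois} studies triangular local lifting rings. Its purpose is to join any two stable flags of $\rhobar|_{G_{F_v}}$ by a chain of partially split crystalline lifts. In section \ref{sec:coh} we patch cohomology by the method of Calegari and Geraghty \cite{CG}, at all levels at $l$ simultaneously, as in \cite{GN}. We do not assume that the patched complex has cohomology in only one degree, so we work with alternating sums of cycles, an idea taken from \cite{ACC} and \cite{LLH}.

In section \ref{sec:eigen} we attach in this way an integer to each component of the trianguline variety, and prove that all the components lying over a generic crystalline point receive the same integer. This adapts the comparison of cycles by which Breuil, Hellmann and Schraen construct companion points on eigenvarieties for definite unitary groups \cite{BHS2}; for $\GL_2$ over $\Q$ the relation between splitting and overconvergent companions is due to Breuil and Emerton \cite{BE}. Patching lets us apply this characteristic zero mechanism at purely local lifts, so that neither a global lift nor base change is needed. The main theorem is proved in section \ref{sec:main}, and section \ref{sec:serre} gives the consequences for Serre weights.

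\section{Notation}
Fix $n\ge2$ and a prime $l>n$. Let $E\subset\Qlbar$ be a finite extension of $\Q_l$ with ring of integers $\bigO$, uniformiser $\varpi$ and residue field $k$. We enlarge $E$ when convenient, and irreducible components of rigid spaces are always geometric ones. The cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$. We regard characters of a local Galois group $G_M$ as characters of $M^\times$, with geometric Frobenius corresponding to a uniformiser.

Let $M/\Q_l$ be finite, with residue field of order $q$. For $\lambda\in(\Z^n)^{\Hom(M,E)}$ put $h_{\tau,j}=\lambda_{\tau,n+1-j}+j-1$, and let $\chi_j^\lambda$ be the character $\prod_\tau\tau^{-h_{\tau,j}}$ of the inertia group $I_M$. If $\lambda$ is dominant, put
\[J(\lambda)=\{1\le j<n: h_{\tau,j+1}=h_{\tau,j}+1\text{ for all }\tau\},\]
and call $\lambda$ \emph{regular} if this set is empty. A crystalline representation has \emph{weight} $\lambda$ if its Hodge--Tate weights are the $h_{\tau,j}$. It is \emph{ordinary} if moreover it can be made upper triangular with diagonal characters $\psi_j$ satisfying $\psi_j|_{I_M}=\chi_j^\lambda$. It is \emph{generic} if the eigenvalues $\varphi_j$ of its linearised Frobenius satisfy $\varphi_i/\varphi_j\notin\{1,q\}$ for $i\ne j$.

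When $\lambda$ is regular, every upper triangular representation with $\psi_j|_{I_M}=\chi_j^\lambda$ is crystalline (\cite[\S3.1]{GG}). It is also generic, since $\varphi_{j+1}/\varphi_j$ has larger valuation than $q$. All flags below are full flags.

\section{Galois deformations}\label{sec:galois}
Let $M/\Q_l$ have degree $d$. Let $B\subset\GL_n$ be the upper triangular subgroup, and $B_m\subset B$ the subgroup on which the $(m,m+1)$ entry vanishes. Let $H$ be $B$ or some $B_m$, let $\Phi$ be the set of positions $(i,j)$, $i<j$, allowed in $H$, and put $D=(d+1)|\Phi|$.

\subsection{Triangular representations with fixed diagonal}
Let $\kappa$ be a finite extension of $k$, $E$ or $k((X))$, and let $\chi=(\chi_1,\dots,\chi_n)$ be continuous characters $G_M\to\kappa^\times$. If $H=B_m$, assume that $\chi_m\ne\chi_{m+1}$. Put
\[\Phi_\chi=\{(i,j)\in\Phi:\chi_i=\chi_j\epsilon\},\qquad e(\chi)=\#\{j:(i,j)\in\Phi_\chi\text{ for some }i\}.\]
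For a $\kappa$-algebra $A$, let $\Rep_\chi(A)$ be the set of homomorphisms $G_M\to H(A)$ with diagonal $\chi$ whose entries lie in $\mathrm{Cont}(G_M,\kappa)\otimes_\kappa A$. If $(j,j+1)\in\Phi_\chi$, the $(j,j+1)$ entry gives a class in $H^1(G_M,\kappa(\epsilon))$. Its valuation, in the sense of Kummer theory, is a function $\val_j$ on $\Rep_\chi$. Up to a scalar this is the cup product with a non-zero unramified class in $H^1(G_M,\kappa)$.

\begin{lem}\label{fibre}
The functor $\Rep_\chi$ is represented by a closed subscheme of the affine space $\prod_\Phi Z^1(G_M,\chi_i\chi_j^{-1})$ of dimension $D+|\Phi_\chi|$. It is defined by one equation for each $(i,j)\in\Phi_\chi$, of the form
\[Q_{ij}+(\text{higher order terms})=0,\qquad Q_{ij}=\sum_{i<s<j}[z_{is}]\cup[z_{sj}].\]
We have $\dim\Rep_\chi\le D+e(\chi)$. If $(j,j+1)\in\Phi_\chi$, the locus $\val_j=0$ has dimension less than $D+e(\chi)$.
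\end{lem}
\begin{proof}
A map $(1+x)\chi$ is a homomorphism exactly when the cochains $x_{ij}$ satisfy $dx_{ij}=-\sum_sx_{is}\cup x_{sj}$. Choose linear complements to the spaces of cocycles and coboundaries, and solve by induction on $j-i$. The right side is a cocycle, a solution exists if and only if its class vanishes, and the solutions are then parametrised by their components $z_{ij}\in Z^1$. By local duality and the Euler characteristic formula (valid for these coefficients, see \cite{Nek}), $H^2(G_M,\chi_i\chi_j^{-1})$ has dimension $1$ if $(i,j)\in\Phi_\chi$ and $0$ otherwise, and $\dim Z^1=d+1+\dim H^2$. This gives the equations. They are homogeneous if $z_{ij}$ has degree $j-i$, so all the components of the loci in question contain the origin.

For each $j$ discard the pair $(i,j)\in\Phi_\chi$ with $i$ largest, if there is one. There remain $|\Phi_\chi|-e(\chi)$ pairs. The codimension at the origin of the zero set of some polynomials cannot increase when we restrict them to a linear subspace or pass to initial forms. It therefore suffices to turn the remaining $Q_{ij}$ and the $\val_j$ into pairwise coprime monomials by these operations. Let $N(i)$ be the number of $a\le i$ with $\chi_a=\chi_i$.

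Suppose first that $\epsilon\ne1$ as a character to $\kappa^\times$. Choose independent classes $u_0,u_1\in H^1(G_M,\kappa)$ with $u_1$ unramified, and classes $u_0^*,u_1^*\in H^1(G_M,\kappa(\epsilon))$ dual to them, and represent them by cocycles. Restrict to the subspace
\[z_{ab}=\begin{cases}L_{ab}u_0+R_{ab}u_1&\text{if }\chi_a=\chi_b,\\ L_{ab}u_1^*+R_{ab}u_0^*&\text{if }\chi_a=\chi_b\epsilon,\\0&\text{otherwise.}\end{cases}\]
Then $\val_j$ becomes a non-zero multiple of $L_{j,j+1}$, and
\[Q_{ij}=\sum_s\pm(L_{is}R_{sj}+R_{is}L_{sj}),\]
where $i<s<j$ and $\chi_s\in\{\chi_i,\chi_j\}$. Give $L_{ab}$ degree $a$ and $R_{ab}$ degree $-b$; the terms of lowest degree are the $L_{is}R_{sj}$. Next let $p(s)$ be the number of $a\le s$ with $\chi_a\in\{\chi_i,\chi_j\}$, and use the degrees
\[\deg L_{is}=p(s)^2-2p(s)N(i),\qquad\deg R_{sj}=-2p(s)N(j).\]
These depend only on the variable, because $\chi_i$ and $\chi_j$ determine each other. Up to a constant depending on $(i,j)$, the degree of $L_{is}R_{sj}$ is $(p(s)-N(i)-N(j))^2$. Since $(i,j)$ was not discarded, $p(i)<N(i)+N(j)<p(j)$. The initial form is therefore the single monomial $L_{is}R_{sj}$ with
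\begin{equation}\label{mid}p(s)=N(i)+N(j).\end{equation}
By this equation either variable determines $(i,j)$, so the monomials are pairwise coprime.

The case $s=i+1$, $\chi_s\ne\chi_i$ does not occur, since (\ref{mid}) would give $s=j$. The case $s=j-1$, $\chi_s\ne\chi_j$ forces $N(i)=N(s)-1$, and if $H=B_m$ and $s=m$ this is a discarded pair. Hence our monomials are coprime to the $\val_j$, and they do not involve the variables which are absent for $B_m$.

Now suppose that $\epsilon=1$. Then $\zeta_l\in M$, so $H^1(G_M,\kappa)$ is a symplectic space of dimension $d+2\ge4$. Choose orthogonal hyperbolic pairs $(u_0,u_0^*)$, $(u_1,u_1^*)$ with $u_1$ unramified. Put $z_{ab}=\sum_{c=0,1}(L^c_{ab}u_c+R^c_{ab}u_c^*)$ if $\chi_a=\chi_b$, and $z_{ab}=0$ otherwise. The same argument, with $2N(s)+c$ in place of $p(s)$, gives the coprime monomials $L^c_{is}R^c_{sj}$ with $2N(s)+c=N(i)+N(j)$. Here $i<s<j$ because $N(j)-N(i)\ge2$. Finally $\val_j$ becomes a multiple of $R^1_{j,j+1}$, which occurs in none of these monomials.
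\end{proof}

\subsection{Local lifting rings}
Let $\rhobar:G_M\to H(k)$ have diagonal $(\mubar_1,\dots,\mubar_n)$, with $\mubar_m\ne\mubar_{m+1}$ if $H=B_m$. Let $R_H$ represent the $H$-valued lifts of $\rhobar$, and $\Lambda$ the lifts $(\psi_j)$ of its diagonal. Obstruction theory and the Euler characteristic formula, applied to the Lie algebra of the unipotent radical of $H$, give a presentation
\begin{equation}\label{pres}R_H\cong\Lambda[[X_1,\dots,X_{D+b}]]/(f_1,\dots,f_b).\end{equation}

Let $\mf P$ be a prime of $R_H$ lying over $\mf Q\subset\Lambda$. If $\mf Q$ is maximal, the \emph{test point} of $\mf P$ is the maximal ideal of $R_H$. Otherwise a test point is a one-dimensional prime $\mf p\supset\mf P$, not lying over the maximal ideal of $\Lambda$, at which the same relations $\psi_i=\psi_j\epsilon$ hold as modulo $\mf P$. Such primes are dense in $\Spec R_H/\mf P$.

\begin{lem}\label{test}
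Let $\mf p$ be a test point of $\mf P$, lying over $\mf q\subset\Lambda$. Let $\rho_{\mf p}$ be the representation over its residue field $\kappa$, let $\chi$ be the diagonal of $\rho_{\mf p}$, and let $\widehat\bigO$ be the completed local ring of $\Rep_\chi$ at $\rho_{\mf p}$. There is a flat local map $(R_H)_{\mf p}/\mf q\to\widehat\bigO$ with Artinian closed fibre, and
\[\dim R_H/\mf P-\dim\Lambda/\mf Q\le\dim\widehat\bigO/\mf P\widehat\bigO\le D+e(\chi).\]
\end{lem}
\begin{proof}
If $\mf Q$ is maximal then $\widehat\bigO=R_H/\mf Q$. Otherwise the valuation ring $\bigO_\kappa$ is finite over $\Lambda/\mf q$. Every continuous lift of $\rho_{\mf p}$ to an Artinian $\kappa$-algebra is defined over a finite local $\bigO_\kappa$-subalgebra, so $\widehat\bigO$ is the completed local ring of $R_H\otimes_\Lambda\kappa$ at $\rho_{\mf p}$ (cf.\ \cite[\S2.3]{Kis}). This gives the map. The inequalities follow from the fibre dimension inequality for $(\Lambda/\mf Q)_{\mf q}\to(R_H/\mf P)_{\mf p}$ and Lemma \ref{fibre}.
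\end{proof}

Call a dominant $\lambda$ \emph{compatible} with $\mubar$ if $\chi_j^\lambda$ lifts $\mubar_j|_{I_M}$ for all $j$. The conditions $\psi_j|_{I_M}=\chi_j^\lambda$ then define quotients $\Lambda^\lambda$ and $R_H^\lambda$. Similarly, if $\zeta$ is an $n$-tuple of characters of $\mu_{l^\infty}(M)$, requiring $(\psi_j)$ to restrict to $\zeta$ defines quotients $\Lambda_\zeta$ and $R_{H,\zeta}$. The rings $\Lambda^\lambda$ and $\Lambda_\zeta$ are power series rings over $\bigO$ with respectively $1$ and $d+1$ variables for each $\psi_j$. A single embedding $\tau$ generates the character group of the roots of unity of $M$, so each $\zeta$ is the restriction of $(\chi_j^\lambda)$ for some regular compatible $\lambda$.

Related results are proved in \cite{Ger} and \cite{Tho15} for trivial $\rhobar$, and crystalline lifts of an arbitrary $\rhobar$ are constructed in \cite{EG}. We need to keep track of the flags, for every $M$.

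\begin{prop}\label{rings}
Let $\lambda$ be compatible with $\mubar$.
\begin{enumerate}
\item $R_H^\lambda$ is an $\bigO$-flat complete intersection of relative dimension $n+D$. In particular it has a $\Qlbar$-point.
\item For every $\zeta$, the ring $R_{B,\zeta}$ is normal of dimension $1+n(d+1)+D$.
\item If $R_B^\lambda$ has a crystalline $\Qlbar$-point, then it has a $k'[[X]]$-point, with $k'/k$ finite, at which $\psi_j\ne\psi_{j+1}\epsilon$ for all $j\in J(\lambda)$.
\end{enumerate}
\end{prop}
\begin{proof}
We use Lemma \ref{test} and write $e=e(\chi)$. Modulo $\mf Q$, there are $e$ characters $\psi_j$ which are determined by earlier ones.

(1) For a prime $\mf P$ of $R_H^\lambda/\varpi$ we have $\dim\Lambda/\mf Q\le n-e$. Hence $\dim R_H^\lambda/\varpi\le n+D$, so $\varpi,f_1,\dots,f_b$ is a regular sequence in $\Lambda^\lambda[[X_1,\dots,X_{D+b}]]$.

(2) For a prime $\mf P$ of $R=R_{B,\zeta}$ we have $\dim\Lambda/\mf Q\le\dim\Lambda_\zeta-(d+1)e$, so that
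\[\dim R/\mf P\le\dim\Lambda_\zeta+D-de.\]
By (\ref{pres}), $R$ is a complete intersection of the stated dimension. By Serre's criterion it suffices to show that if $\mf P$ has height at most one then $R_{\mf p}$ is regular for some test point $\mf p$. For such a $\mf P$ the ideal $\mf Q$ is not maximal, since $e<n$. If $e=0$ then $R_{\mf p}/\mf q$ is regular of dimension $D$. The maximal ideal of $R_{\mf p}$ is then generated by $\dim(\Lambda_\zeta)_{\mf q}+D=\dim R_{\mf p}$ elements, as required.

Otherwise $d=e=1$ and all our inequalities are equalities. Then $\mf Q$ is defined by a single relation $\psi_i=\psi_j\epsilon$ and has characteristic zero, $\Phi_\chi=\{(i,j)\}$, the scheme $\Rep_\chi$ is the whole affine space of dimension $D+1$, and $\mf P\widehat\bigO=0$. Thus $Q_{ij}=0$, which by local duality forces $j=i+1$. The $2\times2$ block in positions $i,i+1$ has non-abelian image over $\widehat\bigO$, and hence over $R/\mf P$. Choose $\mf p$ of characteristic zero at which this block is non-split. The character $\epsilon$ occurs just once in $\operatorname{Lie}B$, and non-splitness shows that it is not a quotient. So $H^2(G_M,\operatorname{Lie}B)=0$. The completion of $R_{\mf p}$ is the $B$-valued lifting ring of $\rho_{\mf p}$, and is therefore regular.

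(3) For $j\in J(\lambda)$ let $\alpha_j\in R_B^\lambda$ be the value on Frobenius of the unramified character $\psi_j\psi_{j+1}^{-1}\epsilon^{-1}$. Restricting the $(j,j+1)$ entry to $I_M$ and taking the valuation of its Kummer class defines $\val_j\in R_B^\lambda$. Invariance under Frobenius gives $(\alpha_j-1)\val_j=0$.

At the given crystalline point the Frobenius eigenvalues have distinct valuations, and the flag in $D_{\mathrm{cris}}$ consists of the partial sums of the eigenspaces. Multiply Frobenius on the $j$th eigenspace by $(1+X)^j$. This gives compatible triangular crystalline lifts over the rings $E[X]/(X^N)$, and so a map $R_B^\lambda\to E[[X]]$ which kills no $\alpha_j-1$. A minimal prime $\mf P_0$ contained in its kernel contains all the $\val_j$. Let $\mf P$ be minimal over $(\mf P_0,\varpi)$; by (1) it has dimension $n+D$. If some $\alpha_j-1$ lay in $\mf P$, the last assertion of Lemma \ref{fibre} would make this dimension less than $(n-e)+D+e$. So we may take a one-dimensional prime which contains $\mf P$ and none of the $\alpha_j-1$.
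\end{proof}

\subsection{The trianguline variety}\label{sec:tri}
Let $\rhobar:G_M\to\GL_n(k)$ have universal lifting ring $R^\square$, with rigid generic fibre $\mf X$. Let $\mc T$ and $\mc W$ be the spaces of characters of $(M^\times)^n$ and $(\bigO_M^\times)^n$. The trianguline variety $\Xtri\subset\mf X\times\mc T$ is the Zariski closure of the set of $(r,\delta)$ such that $\delta$ is the parameter of a triangulation of $r$ and is regular in the sense of \cite{BHS1}. This set is Zariski open in $\Xtri$, which is equidimensional of dimension $n^2+dn(n+1)/2$ (\cite[Th\'eor\`eme 2.6]{BHS1}).

For any $\lambda$ and any $\varphi\in(\Qlbar^\times)^n$, define $\delta(\lambda,\varphi)\in\mc T$ by
\[\delta(\lambda,\varphi)_j=\mathrm{unr}(\varphi_j)\prod_\tau\tau^{-h_{\tau,j}}.\]
The dot action of $W=S_n^{\Hom(M,E)}$ on $\lambda$ permutes the $h_{\tau,j}$. If $r$ is generic crystalline of weight $\lambda$, the diagonal $\delta$ of any stable flag of $r$ has the form $\delta(w\cdot\lambda,\varphi)$, and $(r,\delta)\in\Xtri$.

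\begin{thm}[Breuil--Hellmann--Schraen]\label{bhs}
Let $r\in\mf X$ be generic crystalline of weight $\lambda$, and let $\varphi$ be an ordering of its Frobenius eigenvalues. Put $x_w=(r,\delta(w\cdot\lambda,\varphi))$. If $x_w\in\Xtri$, then $\Xtri$ is normal and Cohen--Macaulay at $x_w$, and its completion there embeds in $\Spec\widehat\bigO_{\mf X,r}$. Let $\mf Z_w$ be the cycle on $\Spec\widehat\bigO_{\mf X,r}$ given by the fibre of $\Xtri\to\mc W$ through $x_w$, and put $\mf Z_w=0$ if $x_w\notin\Xtri$. The non-zero $\mf Z_w$ are linearly independent, and $\sum_w(-1)^{\ell(w)}\mf Z_w$ is the cycle $\mf Z_{\mathrm{cr}}$ of crystalline lifts of $r$.
\end{thm}
\begin{proof}
See Corollary 3.7.10, Theorem 4.2.3 and \S4.3 of \cite{BHS2}, where the indexing differs by the longest element. It is shown there that $\mf Z_w=\sum_{w'}P_{w,w'}(1)\mf C_{w'}$, where the $P_{w,w'}$ are the Kazhdan--Lusztig polynomials and $\mf C_1=\mf Z_{\mathrm{cr}}$. The $\mf C_{w'}$ with $x_{w'}\in\Xtri$ are linearly independent, and the others vanish. The matrix $(P_{w,w'}(1))$ is unitriangular, and $\sum_w(-1)^{\ell(w)}P_{w,w'}(1)=0$ for $w'\ne1$ by the Weyl character formula.
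\end{proof}

Let $\mc G_\zeta$ be the projective $R^\square$-scheme of stable flags whose diagonal restricts to $\zeta$. Its closed points are the stable flags $\Fl$ of $\rhobar$, and its completed local ring at $\Fl$ is a power series ring in $n(n-1)/2$ variables over $R_{B,\zeta}$. By Proposition \ref{rings}(2), the connected component containing $\Fl$ is integral of dimension $1+\dim\Xtri$. Its ring of global functions is a domain finite over $R^\square$, and so has irreducible rigid generic fibre (\cite[Theorem 2.3.1]{Con}). The image $Y(\Fl,\zeta)$ of this fibre in $\mf X\times\mc T$ is an irreducible analytic subset of dimension at most $\dim\Xtri$. It consists of the pairs $(r,\delta)$ with $\delta$ the diagonal of a flag on that connected component.

\begin{lem}\label{unitary}
An irreducible component of $\Xtri$ containing a point at which $\delta$ takes unit values is equal to some $Y(\Fl,\zeta)$.
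\end{lem}
\begin{proof}
The component has a non-empty admissible open subset on which $\delta$ is unit-valued and is the parameter of a triangulation. Such a triangulation has \'etale graded pieces, so comes from a stable flag. The open subset therefore lies in the union of the finitely many $Y(\Fl,\zeta)$. We conclude by irreducibility and comparison of dimensions.
\end{proof}

\section{Ordinary cohomology}\label{sec:coh}
\subsection{Locally symmetric spaces}
Let $F$ be an imaginary CM field with maximal totally real subfield $F^+$. Put $G=\prod_{v|l}\GL_n(F_v)$ and $K=\prod_{v|l}\GL_n(\bigO_{F_v})$, and let $I\subset K$ be the upper triangular Iwahori subgroup. Fix a tame level $K^l=\prod_{v\nmid l}K_v$, with $K_v\subset\GL_n(\bigO_{F_v})$, such that $K^lK$ is neat. For $J\subset K$ open, let $X_{K^lJ}$ be the locally symmetric space for $\GL_n/F$ of \cite[\S2]{ACC}.

Let $S$ be the set of places above a finite set of rational primes, containing the places above $l$ and those at which $F/\Q$ or $K^l$ is ramified. An irreducible $\rhobar:G_F\to\GL_n(k)$ unramified outside $S$ determines a maximal ideal $\m$ of the Hecke algebra away from $S$. Put
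\[q_0=\tfrac12n(n-1)[F^+:\Q],\qquad l_0=n[F^+:\Q]-1.\]

For dominant $\lambda=(\lambda_v)_{v|l}$ let $\V_\lambda$ be the dual Weyl module over $\bigO$, and $\Vbar_\lambda=\V_\lambda/\varpi$. Let $P_\lambda\subset\Vbar_\lambda$ be the $K$-submodule generated by the lowest weight line. Choose uniformisers $\varpi_v$, and put $\eta_{v,j}=\diag(\varpi_v1_j,1_{n-j})$ and $\eta=\prod_{v,j}\eta_{v,j}$. As in \cite{GG}, we rescale the action of these elements on $\V_\lambda$ so that they fix the lowest weight line, and set
\[T_{v,j}=[K\eta_{v,j}K],\qquad U_{v,j}=[I\eta_{v,j}I],\qquad U=\prod_{v,j}U_{v,j},\qquad U_{v,0}=1.\]
The ordinary part of cohomology is the summand on which these operators are invertible. With $q_v$ the order of the residue field at $v$, put
\begin{equation}\label{phi}
\varphi_{v,j}=q_v^{j-1}\prod_\tau\tau(\varpi_v)^{\lambda_{\tau,n+1-j}}\cdot U_{v,j}/U_{v,j-1}.
\end{equation}
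Then $\mc A=E[\varphi_{v,j}^{\pm1}]$ is the Bernstein subalgebra of the Iwahori--Hecke algebra of $G$. The centre $\mc Z$ of the latter is the ring of invariants of $\prod_vS_n$ in $\mc A$, and for each $v$ the $\varphi_{v,j}$ are the roots of the usual Hecke polynomial.

Regular algebraic cuspidal representations contribute to cohomology at any level at which they have fixed vectors, and $H^i(X_{K^lJ},\V_\lambda)_\m[1/l]=0$ unless $q_0\le i\le q_0+l_0$ (\cite[Theorem 2.4.10]{ACC}).

\subsection{Hecke complexes}
Triangulating the Borel--Serre compactification gives a bounded complex $C$ of finite free right $\bigO[[K]]$-modules such that $C\otimes_JV$ computes $H^*(X_{K^lJ},V)$. For open subgroups $J,J'\subset K$ and $g\in G$, an operator $[J'gJ]$ is defined by any $J'$-linear map $\bigO[[J'gJ]]\otimes_JV\to V'$ of coefficients. Taking $V=\bigO[[J]]$, we see that all these operators are induced by one $J$-linear chain map
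\begin{equation}\label{corr}C\to C\otimes_{J'}\bigO[[J'gJ]].\end{equation}
On singular cochains the operators compose by the usual double coset rules, so the maps (\ref{corr}) satisfy these rules up to homotopy.

A \emph{Hecke complex} over a complete local $\bigO$-algebra $A$ will mean a bounded complex of finite projective $A[[K]]$-modules, with maps (\ref{corr}) satisfying these rules up to homotopy. We then write $H^*(J,V)=H^*(C\otimes_JV)$, and $\res$ for restriction from $K$ to $I$. The first two parts of the next lemma are standard in Hida theory. The third is a form of Herzig's change of weight \cite{Her}.

\begin{lem}\label{level}
Let $C$ be a Hecke complex.
\begin{enumerate}
\item The module $H^*(I,\Vbar_\lambda)[U^{-1}]$, with its operators $U_{v,j}$, depends only on the characters $\chi_j^{\lambda_v}$ modulo $\varpi$.
\item The map $H^*(K,\Vbar_\lambda)\to H^*(I,\Vbar_\lambda)[U^{-1}]$ intertwines $T_{v,j}$ and $U_{v,j}$.
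\item Put $f=\prod_v\prod_{j\in J(\lambda_v)}(1-U_{v,j-1}U_{v,j+1}/U_{v,j}^2)$. Then $fH^*(I,\Vbar_\lambda)[U^{-1}]$ lies in the $k[U_{v,j}^{\pm1}]$-span of the image of $H^*(K,P_\lambda)$.
\end{enumerate}
\end{lem}
\begin{proof}
On $\Vbar_\lambda$ the element $\eta$ acts as the projection to the lowest weight line. The kernel of this projection is stable under $I$ and the $\eta_{v,j}$, and $U$ kills its cohomology. This proves (1).

Identities between integral Hecke operators can be checked over $E$, and hence on generic unramified principal series. Let $\mc A^\circ=\bigO[U_{v,j}^{\pm1}]$. For $i<j$, formula (\ref{phi}) shows that $\varphi_{v,j}/(q_v\varphi_{v,i})$ lies in $\varpi\mc A^\circ$, unless $j=i+1$ and $i\in J(\lambda_v)$, when it equals $U_{v,i-1}U_{v,i+1}/U_{v,i}^2$. In particular $\varphi_{v,j}/\varphi_{v,i}\in\varpi\mc A^\circ$. Now $T_{v,j}$ acts as a multiple of the $j$th elementary symmetric function of the $\varphi_{v,i}$, whose first term is $U_{v,j}$ and whose other terms lie in $\varpi\mc A^\circ$. This proves (2).

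For (3) let $\Theta=\res\circ[K\eta I]$, which modulo $\varpi$ factors through $H^*(K,P_\lambda)$. Macdonald's formula for the spherical function (\cite[\S4]{Cas}) says that, in a basis of $\mc A$-eigenvectors of a generic principal series, $\Theta$ has the same diagonal entries as $Uc$, where
\[c=\prod_v\prod_{i<j}\frac{1-\varphi_{v,j}/(q_v\varphi_{v,i})}{1-\varphi_{v,j}/\varphi_{v,i}}.\]
Expand $\prod_{w\ne1}(X-w(U))=\sum_aX^ab_a$, where $w$ runs over $\prod_vS_n$. Evaluating on eigenvectors gives
\[\sum_aU^a\,\Theta\,b_a=Uc\prod_{w\ne1}(U-w(U)).\]
Here $w(U)\in\varpi\mc A^\circ$ for $w\ne1$. Multiply on the right by the denominator of $c$ and a large power of $U$. We obtain an identity of integral operators whose right side is congruent to $f$ times a power of $U$, and (3) follows.
\end{proof}

\subsection{Patching}\label{sec:patch}
From now on we assume that $\m$ occurs in cohomology, and make the following \emph{assumptions}.
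\begin{itemize}
\item[(i)] $\zeta_l\notin F$, and $F$ contains an imaginary quadratic field in which $l$ splits.
\item[(ii)] For each place $u|l$ of $F^+$ there is another place $u'|l$ with $[F^+_u:\Q_l]+[F^+_{u'}:\Q_l]\le\frac12[F^+:\Q]$.
\item[(iii)] $\rhobar(G_{F(\zeta_l)})$ is adequate in the sense of \cite{Tho}.
\item[(iv)] $\rhobar$ is decomposed generic: some prime $p\ne l$ splits completely in $F$, and at each place above $p$ the representation $\rhobar$ is unramified with no two Frobenius eigenvalues in the ratio $p$.
\end{itemize}
Assumption (ii) holds if $l$ splits completely in a subfield of $F^+$ of degree at least $4$, so it does not restrict the individual fields $F_v$. Big subgroups are adequate, and so are all absolutely irreducible subgroups when $l\ge2(n+1)$ (\cite{Tho}).

For $v\in S$ let $R_v^\square$ be the universal lifting ring of $\rhobar|_{G_{F_v}}$. If $v\nmid l$ it is flat and equidimensional of relative dimension $n^2$ (\cite[Theorem 2.5]{Sho}). If $v|l$, its crystalline quotient of weight $\lambda_v$ is flat, with smooth generic fibre of dimension $n^2+[F_v:\Q_l]n(n-1)/2$ (\cite{Kis08}). We use the following known results.

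\begin{prop}\label{tw}
There are integers $h$ and $\nu$, and for each $N\ge1$ a set $Q_N$ of Taylor--Wiles places, tame levels $K_1^l(Q_N)\subset K_0^l(Q_N)\subset K^l$, and a maximal ideal $\m_N$ of Hecke operators away from $S$, with the following properties.
\begin{enumerate}
\item The group $\Delta_N=K_0^l(Q_N)/K_1^l(Q_N)$ is a product of $h$ cyclic $l$-groups of order at least $l^N$. Let $R_N$ be the $\bigO[\Delta_N]$-algebra classifying deformations of $\rhobar$ which are unramified outside $S\cup Q_N$ and satisfy the Taylor--Wiles condition at $Q_N$. Its version $R_N^\square$ framed at $S$ is a quotient of
\[R_\infty=\bigl(\widehat\otimes_{v\in S}R_v^\square\bigr)[[x_1,\dots,x_g]],\qquad g=h-n^2[F^+:\Q].\]
\item For all $\lambda$, the natural map $H^*(X_{K^lK},\V_\lambda)_\m\to H^*(X_{K_0^l(Q_N)K},\V_\lambda)_{\m_N}$ is an isomorphism.
\item For all $\lambda$, let $\mathbb T$ be the Hecke algebra of $H^*(X_{K_1^l(Q_N)K},\V_\lambda)_{\m_N}$, including the $T_{v,j}$. There is an ideal $\mf n$ with $\mf n^\nu=0$ and an $\bigO[\Delta_N]$-algebra map $R_N\to\mathbb T/\mf n$ matching Frobenius polynomials with Hecke polynomials at the unramified places.
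\item For $v|l$ the resulting map on $R_v^\square$ factors through the crystalline quotient of weight $\lambda_v$. After multiplication by a power of $l$ independent of $N$, it matches the characteristic polynomial of crystalline Frobenius with the Hecke polynomial at $v$.
\end{enumerate}
\end{prop}
\begin{proof}
For (1)--(3) see \cite[\S\S6.2, 6.5]{ACC} when the image is enormous, and \cite{MT} when it is adequate. The conditions imposed at $l$ in those papers play no part in these assertions. Part (4) is the main theorem of \cite{Hev} (Theorem 1.4, made precise in \S5). The same combination of results is used in \cite{LLH}.
\end{proof}

Let $S_\infty$ be the power series ring over $\bigO[[\Z_l^h]]$ in $n^2|S|-1$ framing variables, and $\mf a$ its augmentation ideal. Put $t=\dim S_\infty-1-l_0$. Let $R_\infty^\lambda$ be the quotient of $R_\infty$ which is crystalline of weight $\lambda$ above $l$. If it is non-zero, the dimensions recalled above show that it has relative dimension $t$ over $\bigO$.

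\begin{prop}\label{patch}
There is a Hecke complex $C$ over $S_\infty$, a power series ring $P$ over $S_\infty$ acting continuously on $C$ up to homotopy and commuting with the Hecke operators, and a surjection $P\to R_\infty$, with the following properties.
\begin{enumerate}
\item The Hecke complex $C/\mf a$ computes the groups $H^*(X_{K^lJ},V)_\m$.
\item $H^*(K,\V_\lambda)$ is supported on $\Spec R_\infty^\lambda$. At each $\Qlbar$-point of its support over $P[T_{v,j}]$, the Hecke polynomial at $v|l$ is the characteristic polynomial of crystalline Frobenius.
\item For every finite $k[J]$-module $V$, the module $H^*(J,V)$ has dimension at most $t$.
\item There is a subring $A=\bigO[[y_1,\dots,y_t]]$ of $S_\infty$ such that $C$ is homotopy equivalent to a Hecke complex over $A$.
\end{enumerate}
\end{prop}
\begin{proof}
The irreducible $k$-representations of $K$ can be ordered so that each occurs once in some $\Vbar_\lambda$ whose other constituents are smaller (\cite[\S3.3]{GHS}). This allows d\'evissage from the $\Vbar_\lambda$ to all finite coefficients.

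Let $C_0$ be the minimal complex of level $K^l$ localised at $\m$. Let $C_N$ be the minimal complex over $\bigO[\Delta_N][[K]]$ of level $K_1^l(Q_N)$ localised at $\m_N$, with the framing variables adjoined. It is a Hecke complex over a quotient $S_\infty/\mf c_N$, where $\mf c_N\to0$. By Proposition \ref{tw}(2) and d\'evissage, $C_N/\mf a\cong C_0$. So we may identify $C_N^i$ with $(S_\infty/\mf c_N)\widehat\otimes C_0^i$.

Fix a surjection $\bigO[[z]]=\bigO[[z_1,\dots,z_r]]\to R_\infty$. Write the image of each $z_i$ in $R_N^\square$ as a power series in framing variables and Frobenius traces, and substitute Hecke operators for the traces. This gives endomorphisms of $C_N$ which are nilpotent modulo the radical, with exponent bounded independently of $N$. Choose also $\sigma_N:S_\infty\to\bigO[[z]]$ lifting $S_\infty\to R_N^\square$.

Lift the differentials, the $z_i$, the maps (\ref{corr}), and the homotopies expressing the relations between them, to the fixed modules $S_\infty\widehat\otimes C_0^i$. Each of these, and also $\sigma_N$, lies in a compact space independent of $N$, and so has a limit along a fixed non-principal ultrafilter. The relations hold modulo $\mf c_N$, so they hold in the limit. This defines $C$, an action of $P=S_\infty[[z]]$, and, using $\sigma=\lim\sigma_N$, a surjection $P\to R_\infty$. Part (1) holds by construction.

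Consider the elements $y-\sigma(y)$ for $y\in S_\infty$, and the elements of the kernel of $\bigO[[z]]\to R_\infty^\lambda$. Consider also the elements $l^aT_{v,j}-b$, where $a$ is large and $b\in\bigO[[z]]$ lifts the corresponding function of crystalline Frobenius. By Proposition \ref{tw}(3) and (4), each is a limit of operators whose $\nu$th powers vanish on $H^*(C_N\otimes_K\V_\lambda)$. The complexes have bounded length, so bounded powers of these operators are null-homotopic. Passing to the limit gives (2). Part (3) follows by d\'evissage and Shapiro's lemma.

By (3) and prime avoidance there is a regular sequence $\varpi,y_1,\dots,y_t$ in $S_\infty$ such that $H^*(K,V)$ is finite over $A$ for every irreducible $V$. As $S_\infty$ is flat over $A$, the terms of $C$ are projective pseudocompact $A[[K]]$-modules. The reduction of $C$ modulo the radical of $A[[K]]$ has finite cohomology, so the terms of its minimal model over $A[[K]]$ are finitely generated. This proves (4).
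\end{proof}

In what follows $H^*(J,V)$ refers to this complex $C$.

\section{Multiplicities on the eigenvariety}\label{sec:eigen}
\subsection{The patched eigenvariety}
We now use the notation of section \ref{sec:tri} for products over all $v|l$. Theorem \ref{bhs} and Lemma \ref{unitary} pass to these products. Let $\mf S$ and $\mf P$ be the generic fibres of $A$ and $P$. The generic fibre of $R_\infty$ is a product $\mf X^l\times\mf X\subset\mf P$, and
\[\dim(\mf X^l\times\Xtri)=t+\dim\mc W.\]

For $\omega\in\mc W$ let $\mc D_\omega$ be the module of locally analytic distributions of weight $\omega$. It is dual to the space of locally analytic functions on $I$ with $\phi(gb)=(w_0\omega)(b)\phi(g)$ for lower triangular $b$, where $w_0$ reverses the diagonal entries. We identify it with the distributions on the upper unipotent subgroup of $I$, on which $\eta_{v,j}$ acts through conjugation.

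To $\omega$ and non-zero eigenvalues $u_{v,j}$ of the $U_{v,j}$ we attach $\delta\in\mc T$. The character $\delta_{v,j}\epsilon^{j-1}$ is $\omega_{v,n+1-j}^{-1}$ on units and sends $\varpi_v$ to $u_{v,j}/u_{v,j-1}$. For an algebraic weight $\omega=\lambda$, dominant or not, this is $\delta(\lambda,\varphi)$ with $\varphi$ given by (\ref{phi}).

The construction of finite slope cohomology (\cite[\S\S2--4]{Han}, \cite{Urb}) uses only a bounded complex of finite projective modules and its Hecke operators. By Proposition \ref{patch}(4) it applies to $C$ over the base $\mf S\times\mc W$. We obtain coherent sheaves $\mc H^i$ on $\mf P\times\mc T$, with total support $\mc E$, having the following standard properties.
\begin{itemize}
\item[(E1)] $\mc E$ is finite over a Fredholm hypersurface in $\mf S\times\mc W\times\mathbb G_m$, and is covered by affinoids which are finite over affinoid opens of $\mf S\times\mc W$. So $\dim\mc E\le t+\dim\mc W$, and a component of that dimension has Zariski open image in $\mf S\times\mc W$ (\cite[\S4]{Con}).
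\item[(E2)] There is a spectral sequence $\operatorname{Tor}^{\bigO_{\mc W}}_a(\mc H^i,k(\omega))\Rightarrow H^{i-a}(I,\mc D_\omega)^{\mathrm{fs}}$, where fs denotes the finite slope part. Looking at the top degree, every point of $\mc E$ of weight $\omega$ lies in the support of $H^*(I,\mc D_\omega)^{\mathrm{fs}}$.
\item[(E3)] For dominant $\lambda$ there is the locally analytic BGG resolution (\cite{Jon}, \cite[\S3.3]{Urb}), with $a$th term $\bigoplus_{\ell(w)=a}\mc D_{w\cdot\lambda}$. It is equivariant for the unscaled operators, and the module it resolves has finite slope cohomology $H^*(I,\V_\lambda)[1/l]$. The terms with $a>0$ have positive slopes, which tend to infinity as $\lambda$ moves away from the walls. The same holds after twisting $\lambda$ by a character of finite order, with $I$ replaced by a deeper Iwahori subgroup on the classical side.
\end{itemize}

We need one more fact. Let $L$ be a module for the Iwahori--Hecke algebra over $E$, and $e_K$ the spherical idempotent. At a maximal ideal of $\mc Z$ where $\varphi$ is generic, the only simple module comes from an irreducible principal series, so $e_K$ generates the unit ideal. After localising there we therefore have
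\begin{equation}\label{morita}L\cong\mc A\otimes_{\mc Z}e_KL.\end{equation}

\begin{lem}\label{comp}
Every irreducible component of $\mc E$ of dimension $t+\dim\mc W$ is an irreducible component of $\mf X^l\times\Xtri$.
\end{lem}
\begin{proof}
By (E1) the component contains a point of algebraic weight. In a suitable affinoid neighbourhood of this point the valuations of the $u_{v,j}$ are bounded, and the points whose weight is dominant and far from the walls are Zariski dense. At such a point $\varphi$ is generic, by (\ref{phi}). By (E2), (E3) and (\ref{morita}) the point occurs in $H^*(K,\V_\lambda)$. By Proposition \ref{patch}(2), its local Galois representations are crystalline of weight $\lambda$ with Frobenius eigenvalues $\varphi$.

The gaps between the Hodge--Tate weights are large compared with the slopes, so weak admissibility forces the refinement $\varphi$ to be non-critical. The associated triangulation then has parameter $\delta(\lambda,\varphi)$. Hence the component lies in $\mf X^l\times\Xtri$, which has the same dimension.
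\end{proof}

For components $\mf C$ of $\mf X^l$ and $Y$ of $\Xtri$, let $m(\mf C,Y)\in\Z$ be the alternating sum of the generic lengths of the $\mc H^i$ along $\mf C\times Y$. Similarly, by the \emph{cycle} of a graded module or sheaf in a fixed weight we mean the alternating sum of the $t$-dimensional cycles of its terms, taken on the generic fibre. Let $Z_\omega$ be the cycle of $H^*(I,\mc D_\omega)^{\mathrm{fs}}$.

By (E2), the coefficients of $Z_\omega$ are Euler characteristics of Koszul complexes on local parameters of $\mc W$ at $\omega$. By Serre's theorem these are Hilbert--Samuel multiplicities, which depend only on the top-dimensional cycle of a module. Lemma \ref{comp} thus gives
\begin{equation}\label{special}
Z_\omega=\sum_{\mf C,Y}m(\mf C,Y)\,[\mf C]\times[Y]_\omega,
\end{equation}
where $[Y]_\omega$ is the intersection cycle of $Y$ with the fibre over $\omega$. Where $Y$ is Cohen--Macaulay, this is the cycle of the scheme-theoretic fibre.

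\subsection{Comparison of multiplicities}
Let $r\in\mf X$ be crystalline of weight $\lambda$. It lies on a unique component of the smooth space of such representations. Let $m(\mf C,r)$ be the coefficient of the product of $\mf C$ with this component in the cycle of $H^*(K,\V_\lambda)$.

\begin{prop}\label{key}
Suppose that $r$ is generic. Let $\varphi$ be any ordering of its Frobenius eigenvalues, let $w\in W$, and let $Y$ be a component of $\Xtri$ containing $(r,\delta(w\cdot\lambda,\varphi))$. Then $m(\mf C,Y)=m(\mf C,r)$.
\end{prop}
\begin{proof}
We use the notation of Theorem \ref{bhs}. Each $x_w\in\Xtri$ lies on a unique component; let $m_w$ be its multiplicity. Using $\varphi$ as coordinate, regard all the $Z_{w\cdot\lambda}$ as cycles on the same space. By (E3), the cycle of $H^*(I,\V_\lambda)$ is $\sum_w(-1)^{\ell(w)}Z_{w\cdot\lambda}$.

Choose a smooth point $y$ of $\mf C$ lying on no other component of $\mf X^l$, and complete at $(y,r,\varphi)$. The algebra $\mc A$ is \'etale over $\mc Z$ at $\varphi$. So by (\ref{morita}) and Proposition \ref{patch}(2), the cycle of $H^*(I,\V_\lambda)$ becomes $m(\mf C,r)[\mf C]\times\mf Z_{\mathrm{cr}}$. By (\ref{special}), $Z_{w\cdot\lambda}$ becomes $m_w[\mf C]\times\mf Z_w$. Hence
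\[\sum_w(-1)^{\ell(w)}m_w\mf Z_w=m(\mf C,r)\,\mf Z_{\mathrm{cr}}=m(\mf C,r)\sum_w(-1)^{\ell(w)}\mf Z_w.\]
The result follows from the linear independence of the non-zero $\mf Z_w$.
\end{proof}

It remains to find one non-zero multiplicity. Consider the following conditions, in which $\pi$ denotes a regular algebraic cuspidal representation of $\GL_n(\mathbb A_F)$, of weight $\mu$, with $K^l$-fixed vectors and with $\overline r_{l,\iota}(\pi)\cong\rhobar$ for some $\iota:\Qlbar\cong\mathbb C$.
\begin{itemize}
\item[(a)] There is such a $\pi$ which is $\iota$-ordinary at all $v|l$, in the sense of \cite[\S4.1]{GG}.
\item[(b)] The prime $l$ is unramified in $F$, and there is such a $\pi$ which is unramified above $l$ and has $\mu_{\tau,1}-\mu_{\tau,n}\le l-n-1$ for all $\tau$.
\item[(c)] For some $\mu$, the ordinary part of $H^*(X_{K^lI},\Vbar_\mu)_\m$ is non-zero and lies in degrees $[q_0,q_0+l_0]$.
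\end{itemize}

\begin{prop}\label{start}
Suppose that each $\rhobar|_{G_{F_v}}$, $v|l$, has a stable flag, and that one of (a), (b), (c) holds. Then for some $\mf C$, $\Fl$ and $\zeta$, the set $Y(\Fl,\zeta)$ is a component of $\Xtri$ with $m(\mf C,Y(\Fl,\zeta))\ne0$.
\end{prop}
\begin{proof}
We use \cite[Lemma 6.2]{CG}: over a regular local ring, a complex of finite free modules in degrees $[q_0,q_0+l_0]$ whose cohomology is non-zero of codimension at least $l_0$ has cohomology in one degree only, of codimension exactly $l_0$.

In case (a), choose an Iwahori subgroup $J$ of sufficient depth and a finite order character $\theta$ of its torus, such that $\pi$ contributes to the ordinary cohomology of $\V_\mu\otimes\theta$. Let $C'$ be the ordinary summand of $C\otimes_J(\V_\mu\otimes\theta)$. By Proposition \ref{patch}(3), $H^*(C')$ has codimension at least $l_0$ over $S_\infty$. The cohomology of $(C'/\mf a)[1/l]$ is non-zero and lies in degrees $[q_0,q_0+l_0]$. Applying the lemma over $(S_\infty)_{\mf a}$ shows that the cycle of $H^*(C')$ is non-zero. In case (c) we take $J=I$ and $\theta=1$ and apply the lemma over $S_\infty$ itself. The conclusion is the same, because by Proposition \ref{patch}(3) the components of codimension $l_0$ have characteristic zero.

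In both cases (E3) identifies this cycle with the slope zero part of some $Z_\omega$. By (\ref{special}), some $Y$ with $m(\mf C,Y)\ne0$ contains a point at which $\delta$ is unit-valued, and Lemma \ref{unitary} applies.

In case (b) the same argument shows that the cycle of $H^*(K,\V_\mu)$ is non-zero. The crystalline lifting rings are formally smooth by Fontaine--Laffaille theory, so for some $\mf C$ we have $m(\mf C,r)\ne0$ for all $r$ of weight $\mu$. A flag of Fontaine--Laffaille modules can be lifted by lifting its triangular Frobenius matrices arbitrarily (cf.\ \cite[Lemma 1.4.2]{BLGGT}). A general choice of diagonal entries gives a generic $r$ with a stable flag. Now apply Proposition \ref{key} and Lemma \ref{unitary} to the diagonal of this flag.
\end{proof}

\section{Existence of companion forms}\label{sec:main}
\subsection{}
Assume the hypotheses of Proposition \ref{start}, and fix $\mf C$ as there. A collection $\Fl=(\Fl_v)_{v|l}$ of stable flags of the $\rhobar|_{G_{F_v}}$ will be called \emph{automorphic} if, for some $\zeta$, the set $Y(\Fl,\zeta)$ is a component of $\Xtri$ with $m(\mf C,Y(\Fl,\zeta))\ne0$.

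\begin{prop}\label{flags}
Every collection of stable flags is automorphic.
\end{prop}
\begin{proof}
At least one is, by Proposition \ref{start}. A minimal gallery of given type between two flags is unique, so if its ends are stable then all its members are. It therefore suffices to pass from an automorphic $\Fl$ to a collection $\Fl'$ which differs from it only at one place $v$, and only in the $m$th step. Let $\zeta$ be as in the definition for $\Fl$. In a basis adapted to both flags, $\rhobar|_{G_{F_v}}$ takes values in $B_m(k)$. Let $(\mubar_j)$ be its diagonal.

If $\mubar_m=\mubar_{m+1}$, every choice of the $m$th step is stable. The two flags then lie on a projective line in $\mc G_\zeta$, so $Y(\Fl',\zeta)=Y(\Fl,\zeta)$.

Otherwise choose a regular weight $\lambda$ which is compatible with the diagonal of $\Fl$ and restricts to $\zeta$. Apply Proposition \ref{rings}(1) with $H=B_m$ at $v$ and $H=B$ at the other places. This gives a generic crystalline $r\in\mf X$ with stable flags $\mc F$ and $\mc F'$ lifting $\Fl$ and $\Fl'$. Let $\delta$ and $\delta'$ be their diagonals. Then $(r,\delta)\in Y(\Fl,\zeta)$, and $(r,\delta')$ lies on some component $Y'$ of $\Xtri$. Two applications of Proposition \ref{key} give
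\[m(\mf C,Y')=m(\mf C,r)=m(\mf C,Y(\Fl,\zeta))\ne0.\]
By Lemma \ref{unitary}, $Y'$ comes from a connected component of some $\mc G_{\zeta'}$, which contains a flag of $r$ with diagonal $\delta'$. At each place the entries of $\delta'$ are distinct, so this flag is $\mc F'$. The component therefore contains $\Fl'$, and $Y'=Y(\Fl',\zeta')$.
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{main}
Let $F$ be an imaginary CM field, let $l>n\ge2$, and let
\[\rhobar:G_F\to\GL_n(\overline{\mathbb F}_l)\]
be irreducible. Suppose that the following conditions hold.
\begin{enumerate}
\item $F$ and $\rhobar$ satisfy assumptions (i)--(iv) of section \ref{sec:patch}.
\item $\rhobar\cong\overline r_{l,\iota}(\pi)$ for an $\iota$-ordinary regular algebraic cuspidal representation $\pi$ of $\GL_n(\mathbb A_F)$ with $K^l$-fixed vectors. Alternatively, (b) or (c) above holds.
\item $\lambda$ is a dominant weight, and for each $v|l$ the representation $\rhobar|_{G_{F_v}}$ has an ordinary crystalline lift of weight $\lambda_v$. Let $\mubar_{v,1},\dots,\mubar_{v,n}$ be the reductions of its diagonal characters.
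\end{enumerate}
Then $H^*(X_{K^lK},\Vbar_\lambda)$ contains a non-zero class killed by $\m$ on which each $T_{v,j}$ acts by the unit
\[a_{v,j}=\prod_{i=1}^j(\mubar_{v,i}\epsilon^{i-1})(\varpi_v).\]

Suppose instead of (3) only that each $\rhobar|_{G_{F_v}}$ has a stable flag with diagonal $(\mubar_{v,j})_j$, and that $\lambda_v$ is compatible with it. Then $H^*(X_{K^lI},\Vbar_\lambda)$ contains a non-zero class killed by $\m$ on which each $U_{v,j}$ acts by $a_{v,j}$.
\end{thm}
\begin{proof}
Let $\Fl$ be the given collection of flags, or under (3) the reduction of the ordinary flags. By Proposition \ref{flags} there is a $\zeta$ with $\mf C\times Y(\Fl,\zeta)\subset\mc E$. Choose a compatible weight $\lambda'$ restricting to $\zeta$. Let $R_{\mf C}$ be the $\bigO$-flat domain corresponding to $\mf C$, and put
\[R'=R_{\mf C}\,\widehat\otimes\,\bigl(\widehat\otimes_{v|l}R_{B,v}^{\lambda'_v}\bigr),\]
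where the last factors are formed in bases adapted to $\Fl$. Define $P[U_{v,j}]\to R'$ using $P\to R_\infty$ and $U_{v,j}\mapsto\prod_{i\le j}(\psi_{v,i}\epsilon^{i-1})(\varpi_v)$.

Each $\Qlbar$-point of $R'$ gives a point of $\mc E$ of weight $\lambda'$ and slope zero. By (E2) and (E3) it lies in the support of $H^*(I,\V_{\lambda'})$. The ring $R'$ is $\bigO$-flat by Proposition \ref{rings}(1), so these points are dense, and all of $\Spec R'$ maps into this support. By Nakayama's lemma and Lemma \ref{level}(1), $\Spec R'/\varpi$ maps into the support of $H^*(I,\Vbar_\lambda)$.

In particular the localisation $L$ of $H^*(I,\Vbar_\lambda)$ at the ideal $(\m_P,U_{v,j}-a_{v,j})$ is non-zero. The corresponding summand of the perfect complex $C\otimes_I\Vbar_\lambda$ remains non-zero modulo $\mf a$. By Proposition \ref{patch}(1) this proves the last assertion.

Now assume (3). We have $R_{B,v}^{\lambda'_v}/\varpi=R_{B,v}^{\lambda_v}/\varpi$. So Proposition \ref{rings}(3) provides a point of $\Spec R'/\varpi$ at which the unramified characters $\psi_{v,j+1}\epsilon\psi_{v,j}^{-1}$, $j\in J(\lambda_v)$, are all non-trivial. The element $f$ of Lemma \ref{level}(3) does not vanish at this point, and hence $fL\ne0$. By that lemma the composite
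\begin{equation}\label{nonzero}
H^*(K,P_\lambda)\to H^*(K,\Vbar_\lambda)\to L
\end{equation}
is non-zero. By Lemma \ref{level}(2), the localisation of $H^*(K,\Vbar_\lambda)$ at $(\m_P,T_{v,j}-a_{v,j})$ is non-zero. Reducing modulo $\mf a$ as before completes the proof.
\end{proof}

In regular weight the local condition can be read off from $\rhobar$. Unlike the explicit statement in \cite[\S5]{GG}, the following allows $\mubar_{v,i}\mubar_{v,j}^{-1}=\epsilon$.

\begin{cor}
Assume (1) and (2) of Theorem \ref{main}. Suppose that for each $v|l$ the weight $\lambda_v$ is regular and
\[\rhobar|_{G_{F_v}}\cong\begin{pmatrix}\mubar_{v,1}&\cdots&*\\&\ddots&\vdots\\0&&\mubar_{v,n}\end{pmatrix},\qquad\mubar_{v,j}|_{I_{F_v}}=\overline\chi_j^{\lambda_v}.\]
Then $\rhobar$ occurs in $H^*(X_{K^lK},\Vbar_\lambda)$ with $T_{v,j}$-eigenvalues $a_{v,j}$.
\end{cor}
\begin{proof}
Proposition \ref{rings}(1) supplies the lifts required in Theorem \ref{main}.
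\end{proof}

\begin{rem}
Assumptions (i)--(iv) were used only through Proposition \ref{tw}. The range of degrees in (c) is the one conjectured in \cite{CG}; granting that conjecture, the theorem applies to all ordinary torsion eigenclasses satisfying (i)--(iv). We have not proved this unconditionally.
\end{rem}

\section{Serre weights}\label{sec:serre}
\subsection{}
A Serre weight is an irreducible $k$-representation $\sigma$ of $K$, and $\rhobar$ is \emph{modular of weight} $\sigma$ if $H^*(X_{K^lK},\sigma)_\m\ne0$. Every Serre weight is isomorphic to $P_\lambda$ for an $l$-restricted $\lambda$ (\cite[\S6]{GG}); we call such a $\lambda$ a lift of $\sigma$.

\begin{thm}
Assume (1) and (2) of Theorem \ref{main}, and let $\lambda$ be a lift of the Serre weight $\sigma$. If each $\rhobar|_{G_{F_v}}$, $v|l$, has an ordinary crystalline lift of weight $\lambda_v$, then $\rhobar$ is modular of weight $\sigma$.
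\end{thm}
\begin{proof}
The first term of (\ref{nonzero}) is non-zero. Reduce modulo $\mf a$.
\end{proof}

The method also reaches weights which are not ordinary.

\begin{thm}
Assume (1) and (2) of Theorem \ref{main}, and suppose that $\zeta_l\notin F_v$ for all $v|l$. Suppose that each $\rhobar|_{G_{F_v}}$ has an upper triangular generic crystalline lift of weight $\lambda_v$, with its Hodge--Tate weights in any order along the diagonal. Then $H^*(X_{K^lK},\V_\lambda)_\m\ne0$. In particular this holds if each $\rhobar|_{G_{F_v}}$ has a lift of weight $\lambda_v$ which is a sum of crystalline characters.
\end{thm}
\begin{proof}
There is only one $\zeta$. Let $r$ be the collection of lifts, and $\delta$ its diagonal. By Proposition \ref{flags}, $(r,\delta)$ lies on a component of non-zero multiplicity. By Proposition \ref{key}, $m(\mf C,r)\ne0$. Thus $H^*(K,\V_\lambda)\ne0$, and we reduce modulo $\mf a$. For the last assertion, twist the characters by unramified characters with trivial reduction so that their sum is generic.
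\end{proof}

\end{document}
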